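\documentclass[11pt,reqno]{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}
\allowdisplaybreaks[2]

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\PP}{\mathbf{P}}
\newcommand{\N}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Y}{\mathcal{Y}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\FL}{\mathcal{F}L}
\newcommand{\eps}{\varepsilon}
\newcommand{\ft}{\widehat}
\newcommand{\wt}{\widetilde}
\newcommand{\les}{\lesssim}
\newcommand{\ges}{\gtrsim}
\newcommand{\gs}{\mathfrak{g}}
\newcommand{\step}[1]{\smallskip\noindent\underline{\textbf{#1}}\ }

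\begin{document}
\baselineskip = 14pt

\title[The uniqueness threshold for the complex-valued mKdV equation]
{The uniqueness threshold and the Gibbs measure for the complex-valued modified KdV equation in divergence form}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We determine how far outside $H^\frac12(\T)$ the Hamiltonian complex-valued modified Korteweg-de Vries equation $\partial_t u+\partial_x^3u=\pm\partial_x(|u|^2u)$ defines a flow. Consider data for which $\|\PP_{\le N}u_0\|_{H^{1/2}}^2$ grows at most like $\Theta(\log N)$. If $\int^\infty dr/\Theta(r)$ diverges, we prove global well-posedness with unconditional uniqueness. If it converges, we construct data with a continuum of global solutions. Each is a strong limit of smooth solutions, and no two differ by a time-dependent translation and phase rotation. In particular, the equation is well-posed in $H^s(\T)$ if and only if $s\ge\frac12$.

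The Gibbs measure corresponds to the borderline growth $\Theta(r)=r$, and we prove that it is invariant. The positive results hold for all cubic Hamiltonian systems with scalar Airy dispersion.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}

\subsection{The modified Korteweg-de Vries equation}
We are concerned with the complex-valued modified Korteweg-de Vries equation (mKdV) in divergence form on $\T=\R/(2\pi\Z)$:
\begin{equation}\label{mkdv}
\begin{cases}
\partial_t u+\partial_x^3u=\mu\,\partial_x(|u|^2u),\\
u|_{t=0}=u_0,
\end{cases}
\quad (t,x)\in\R\times\T,\quad \mu\in\{1,-1\}.
\end{equation}
It describes transverse waves with two polarizations in plasmas and elastic media \cite{KSC,ES}. It has the same Hamiltonian structure as the real-valued mKdV equation, with energy $\frac12\int|\partial_xu|^2+\frac\mu4\int|u|^4$, and is generally regarded as non-integrable. The other usual extension of mKdV to complex values is the completely integrable equation
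\begin{equation}\label{hirota}
\partial_t u+\partial_x^3u=\pm|u|^2\partial_xu.
\end{equation}

We first recall what is known for real-valued data. Bourgain \cite{BO93} proved local well-posedness in $H^s(\T)$ for $s\ge\frac12$, and Colliander-Keel-Staffilani-Takaoka-Tao \cite{CKSTT03} made this result global. Uniform continuity fails for $s<\frac12$ \cite{CCT}, but well-posedness does not. It holds for $s\ge\frac13$ by energy methods \cite{TT,NTT,MPV}, and in $L^2(\T)$ by complete integrability \cite{KT,Fo}.

For complex-valued data, Chapouto \cite{Ch1} showed that \eqref{hirota} has an obstruction outside $H^\frac12(\T)$: the momentum appears in the resonant part of the nonlinearity and may be infinite. This obstruction is removed by a phase rotation. She proved that the resulting renormalized equation is well-posed in the Fourier-Lebesgue spaces $\FL^{s,p}(\T)$, with norm $\|\langle n\rangle^s\ft f(n)\|_{\ell^p_n}$, for $s\ge\frac12$ and $p<\infty$ \cite{Ch1,Ch2}. She also observed that the argument of \cite{NTT} applies to it in $H^s(\T)$ for $s>\frac13$, and raised the question of invariant measures in the complex-valued setting. Such measures for \eqref{hirota} were constructed in \cite{KNPSV,LPSV}.

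For \eqref{mkdv}, the resonant part is of a different nature. Set
\[
\Lambda(n)=\{(n_1,n_2,n_3)\in\Z^3:\ n_1+n_2+n_3=n,\ (n_1+n_2)(n_1+n_3)(n_2+n_3)\ne0\}.
\]
The $n$-th Fourier coefficient of $\partial_x(|u|^2u)$ equals
\begin{equation}\label{split}
\begin{aligned}
&in\sum_{\Lambda(n)}\ft u(n_1)\overline{\ft u(-n_2)}\ft u(n_3)
-in\big(|\ft u(n)|^2+2|\ft u(-n)|^2\big)\ft u(n)\\
&\qquad+2in\|u\|_{L^2}^2\,\ft u(n)+in\,\Sigma(u)\,\overline{\ft u(-n)},
\qquad \Sigma(u):=\frac1{2\pi}\int_\T u^2\,dx .
\end{aligned}
\end{equation}
The momentum is absent, and in its place is the term $\Sigma(u)\partial_x\overline u$. For real-valued $u$ this term only produces a translation. In general $\Sigma(u)$ is not conserved, and the term loses a derivative and does not generate a symmetry. Periodic third order equations with nonlinearities of this kind were studied by Takaoka \cite{Ta} and Kishimoto-Tsutsumi \cite{KiTs}, but we know of no earlier result deciding uniqueness for \eqref{mkdv} outside $H^\frac12(\T)$.

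Our goal is to find out whether some renormalization gives \eqref{mkdv} a low regularity theory like that of \eqref{hirota}. The answer is that the flow extends beyond $H^\frac12(\T)$ by a logarithm and no further. We measure this with the following spaces, where $\PP_{\le N}$ is the projection onto the frequencies $|n|\le N$.

\begin{definition}
A \emph{growth function} is a function $\Theta:(0,\infty)\to(0,\infty)$ such that $(r'/r)^\frac12\le\Theta(r')/\Theta(r)\le(r'/r)^2$ for $0<r\le r'$. The space $\Y^\Theta$ is defined by the norm
\[
\|f\|_{\Y^\Theta}^2=\sup_{N\ge2}\frac{\|\PP_{\le N}f\|_{H^{1/2}}^2}{\Theta(\log N)}.
\]
\end{definition}

Thus $H^\frac12\subset\Y^\Theta\subset H^s$ for all $s<\frac12$. The dividing line is the Osgood condition
\begin{equation}\label{osgood}
\int_1^\infty\frac{dr}{\Theta(r)}=\infty .
\end{equation}
It holds for $\Theta(r)=r$ and $r\log(e+r)$, and fails for $r\log^2(e+r)$.

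\subsection{Well-posedness and the Gibbs measure}
Our positive results hold for systems. Let $G$ be a symmetric quadrilinear form on $\R^d$, and define $F$ by $F(a,b,c)\cdot e=G(a,b,c,e)$. Consider
\begin{equation}\label{sys}
\partial_tu+\partial_x^3u=\partial_xF(u,u,u),\qquad u(t,x)\in\R^d .
\end{equation}
Equation \eqref{mkdv} is the case $\R^2=\C$, $G(u,u,u,u)=\mu|u|^4$. By a \emph{solution} on an interval $I$ we mean a distributional solution that belongs to $L^\infty_{\rm loc}(I;H^s)$ for some $s>\frac13$.

\begin{theorem}\label{th:gwp}
Let $\Theta$ be a growth function satisfying \eqref{osgood}. For every $u_0\in\Y^\Theta$, equation \eqref{sys} has a global solution $u\in L^\infty_{\rm loc}(\R;\Y^\Theta)$ with data $u_0$. Moreover:
\begin{enumerate}
\item[(i)] every solution with data $u_0$, on any interval containing $0$, coincides with $u$;
\item[(ii)] for all $s>\frac25$ and $T>0$, the map $u_0\mapsto u$ is continuous from $\Y^\Theta\cap H^s$, with the topology of $H^s$, to $C([-T,T];H^s)$.
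\end{enumerate}
In particular, \eqref{sys} is unconditionally globally well-posed in $H^s(\T)$ for $s\ge\frac12$.
\end{theorem}

Let $\rho_0$ be the Gaussian measure with formal density $\exp(-\frac12\|u\|_{H^1}^2)$. The Gibbs measure of \eqref{sys} is
\begin{equation}\label{gibbs}
d\rho=Z^{-1}\mathbf 1_{\{\|u\|_{L^2}\le R\}}\exp\Big(-\frac1{8\pi}\int_\T G(u,u,u,u)\,dx\Big)\,d\rho_0,
\end{equation}
where $0<R<\infty$. We also allow $R=\infty$ if $G(a,a,a,a)\ge0$ for all $a\in\R^d$.

\begin{theorem}\label{th:gibbs}
Let $\Theta(r)=r$. Then $\rho(\Y^\Theta)=1$, and $\rho$ is invariant under the flow of Theorem~\ref{th:gwp}.
\end{theorem}

\begin{remark}
(i) Invariance of the Gibbs measure is due to Bourgain \cite{BO94} for the real-valued mKdV equation, and to Chapouto-Kishimoto \cite{CK} for scalar generalized KdV equations of any degree. These proofs use a gauge transform followed by a contraction argument in a Fourier-Lebesgue type space. The last term of \eqref{split} obstructs that approach.

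\smallskip\noindent
(ii) The proof of uniqueness follows the pattern of Yudovich's theorem \cite{Yu} for the Euler equations. An error of size $\delta$ in $\Sigma(u)$ turns the polarization of the $n$-th mode at the rate $|n|\delta$. This in turn changes $\Sigma(u)$ at the rate $|n||\ft u(n)|^2\delta$. Summing over $|n|\le1/\delta$ suggests $\dot\delta\les\Theta(\log\frac1\delta)\,\delta$. The work lies in showing that the non-resonant terms cost nothing more.
\end{remark}

\subsection{Non-uniqueness}
Our second main result shows that \eqref{osgood} is necessary. Let $\Pi$ be the projection onto the frequencies in $3+4\Z$.

\begin{theorem}\label{th:nonuniq}
Let $\Theta$ be a growth function for which \eqref{osgood} fails. Let $\mu\in\{1,-1\}$, $s<\frac12$ and $\eps>0$. Then there exist $u_0\in\Y^\Theta$ with $\|u_0\|_{\FL^{s,1}}<\eps$, a number $b_*>0$, and global solutions $u^b\in L^\infty_{\rm loc}(\R;\Y^\Theta)$, $0\le b\le b_*$, of \eqref{mkdv}, all with data $u_0$, such that:
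\begin{enumerate}
\item[(i)] each $u^b$ is the limit, in $C([-T,T];H^s)$ for every $T$, of smooth solutions whose data converge to $u_0$ in $\FL^{s,1}$;
\item[(ii)] $\max_{0\le t\le1}\|\Pi u^b(t)\|_{L^2}=b$;
\item[(iii)] $\Pi u^0\equiv0$, while $\Pi u^{b_*}(t)\ne0$ for arbitrarily small $t>0$.
\end{enumerate}
\end{theorem}

Since (ii) and (iii) involve only the moduli of the Fourier coefficients, no gauge transform can identify these solutions. Together with Theorem~\ref{th:gwp}, this gives the following.

\begin{corollary}
Equation \eqref{mkdv} is well-posed in $H^s(\T)$ if and only if $s\ge\frac12$. For $s<\frac12$, $1\le p\le\infty$ and $T>0$, the solution map on smooth data has no extension to a neighborhood of $0$ in $\FL^{s,p}(\T)$ that is continuous into $C([0,T];\mathcal D'(\T))$. This remains true if each smooth solution is first modified by an arbitrary time-dependent translation and phase rotation.
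\end{corollary}

\begin{remark}
(i) The datum in Theorem~\ref{th:nonuniq} is a lacunary sum of circularly polarized waves of alternating handedness. Any large finite collection of them is unstable, through the mean field $\Sigma(u)$, and the growth rate increases with the highest frequency present. When the highest wave saturates, the remaining ones continue the amplification. If \eqref{osgood} fails, a perturbation travels from infinite frequency to a fixed frequency in finite time.

\smallskip\noindent
(ii) Loss of predictability through a chain of ever faster instabilities goes back to Lorenz \cite{Lo}. Rigorous non-uniqueness results for fluids based on instability or on inverse cascades include \cite{Vi,CDP}. For dispersive equations, Christ \cite{Chr} used an inverse cascade, and Gismondi-Ma-Pathak-Radu \cite{GMPR} used convex integration, to construct non-unique solutions in weak senses. The solutions in Theorem~\ref{th:nonuniq} are strong limits of smooth solutions of the unforced equation.

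\smallskip\noindent
(iii) Theorem~\ref{th:nonuniq} is specific to \eqref{mkdv}. It fails for the scalar case of \eqref{sys}, and we make no new claim about \eqref{hirota}.
\end{remark}

The plan of the paper is as follows. Section~\ref{sec:not} fixes notation. Section~\ref{sec:energy} contains the energy estimates, which give global solutions for all data in $H^s$, $s>\frac25$. Section~\ref{sec:nonlin} contains the nonlinear estimate for differences of solutions, which is used for both uniqueness and non-uniqueness. Theorems~\ref{th:gwp} and~\ref{th:gibbs} are proved in Section~\ref{sec:gwp}, and Theorem~\ref{th:nonuniq} in Section~\ref{sec:nonuniq}.

\section{Notation and frequency envelopes}\label{sec:not}

We write $A\les B$ if $A\le CB$, and $A\sim B$ if $A\les B\les A$. From now on $\T$ carries the measure $dx/2\pi$, and $\|\cdot\|$ is the $L^2$-norm. A function $f:\T\to\R^d$ is identified with its sequence of Fourier coefficients $f_n\in\C^d$. The maps $F$, $G$ and the dot product are extended multilinearly to $\C^d$.

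The letters $K,L,W$ denote numbers in $\{1,2,4,\dots\}$. The \emph{block} $K$ is the set $\{K/2<|n|\le K\}$ if $K\ge2$, and $\{|n|\le1\}$ if $K=1$. The projection onto it is $\PP_K$. We often use
\begin{equation}\label{young}
\sum_{n_1+\dots+n_k=0}\ \prod_{j=1}^k|f^j_{n_j}|\le\|f^1\|\,\|f^2\|\prod_{j\ge3}\|f^j\|_{\ell^1},
\qquad \|\PP_Kf\|_{\ell^1}\les K^\frac12\|\PP_Kf\|,
\end{equation}
and the fact that the two largest frequencies in such a sum are comparable.

For $J\in\mathbb N$, the truncated equation is the ODE
\begin{equation}\label{trunc}
\partial_tu+\partial_x^3u=\partial_x\PP_{\le J}F(u,u,u),\qquad u=\PP_{\le J}u .
\end{equation}
Since $H^\frac13\subset L^6$, solutions of \eqref{sys} and \eqref{trunc} satisfy
\begin{equation}\label{lip}
|\partial_t(e^{-in^3t}u_n)|\les|n|\,\|u\|_{H^{1/3}}^3 .
\end{equation}
We always take the representative of $u$ with continuous Fourier coefficients. By the symmetry $(t,x)\mapsto(-t,-x)$, it is enough to treat positive times.

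Let $u$ solve \eqref{sys}, fix $\lambda\in\R$, and put $\wt u_n=e^{-i(n^3+\lambda n)t}u_n$. Define a real symmetric matrix by $A(u)a=3\int_\T F(u,u,a)$. Separating the terms in which some input frequency equals $n$, we get
\begin{equation}\label{inter}
\partial_t\wt u_n=in(A(u)-\lambda)\wt u_n-3inF(\wt u_n,\wt u_n,\wt u_{-n})+\N_n(\wt u,\wt u,\wt u),
\end{equation}
where
\[
\N_n(f^1,f^2,f^3)=in\sum_{\Lambda(n)}e^{-it\Phi}F(f^1_{n_1},f^2_{n_2},f^3_{n_3}),\qquad \Phi=3p_1p_2p_3 .
\]
Here and below, $p_1=n_2+n_3$, $p_2=n_1+n_3$ and $p_3=n_1+n_2$. The eight numbers $\frac12(\pm p_1\pm p_2\pm p_3)$ are $\pm n_1,\pm n_2,\pm n_3$ and $\pm(n_1+n_2+n_3)$.

We use frequency envelopes in the spirit of Tao \cite{Tao}.

\begin{definition}
An \emph{envelope} is a positive sequence $(c_K)$ such that $\gamma_K:=Kc_K^2$ satisfies $2^{-\frac15}\le\gamma_{2K}/\gamma_K\le2^\frac15$. For $0<\delta\le1$ we set
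\[
\Gamma(\delta)=\sum_K\min\Big(1,\frac1{\delta K}\Big)\gamma_K,\qquad
\gamma^*(\delta)=\sup_K\min\Big(1,\frac1{\delta K}\Big)\gamma_K\le\Gamma(\delta).
\]
\end{definition}

With constants depending on an upper bound for $c_1$, an envelope satisfies
\begin{equation}\label{env}
\gamma_K\les K^\frac15,\qquad c_K\les K^{-\frac25},\qquad c_L\les c_K(K/L)^\frac25\quad\text{for }L\ges K.
\end{equation}
Envelopes will be built from the sequences $\nu(K,a)=\min(K/a,a/K)^\frac15$, $a\ge1$, for which
\begin{equation}\label{nu}
\sum_K\min\Big(1,\frac1{\delta K}\Big)\nu(K,a)\les\min\big(1,(\delta a)^{-\frac15}\big).
\end{equation}

\section{Energy estimates}\label{sec:energy}

We use modified energies with a quartic correction, as in the $I$-method \cite{CKSTT03}. Let $m:\R\to\R$ be smooth and even, and let $q(\xi)=\xi m(\xi)$. For $n_1+n_2+n_3+n_4=0$, set
\[
\psi(n_1,n_2,n_3)=\frac1{48}\int_{[-1,1]^3}q'''\Big(\frac{\theta_1p_1+\theta_2p_2+\theta_3p_3}2\Big)\,d\theta .
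\]
This function is even in $p=(p_1,p_2,p_3)$ and symmetric in $n_1,\dots,n_4$. The argument of $q'''$ has modulus at most $\max_j|n_j|$. The fundamental theorem of calculus gives
\[
\sum_{j=1}^4q(n_j)=-3p_1p_2p_3\,\psi=\psi\sum_{j=1}^4n_j^3 .
\]
Integrating first in the variable attached to the largest $|p_j|$, we find
\begin{equation}\label{psi}
|\psi|\le\|q'''\|_{L^\infty},\qquad |n_4\psi|\les\|q'''\|_{L^1},\qquad |\nabla_p\psi|\les\frac{\|q''''\|_{L^1}}{\max_j|p_j|}.
\end{equation}
Define
\[
\E_m(u)=\frac12\sum_nm(n)|u_n|^2+\frac14\sum_{n_1+\dots+n_4=0}\psi\,G(u_{n_1},u_{n_2},u_{n_3},u_{n_4}).
\]
When we differentiate along \eqref{sys}, the quartic terms cancel. Exchanging the two triples of frequencies in the remaining sum, we obtain
\begin{equation}\label{dE}
\frac d{dt}\E_m(u)=-\frac i2\sum_{n_1+\dots+n_6=0}k(\psi-\psi')\,F(u_{n_1},u_{n_2},u_{n_3})\cdot F(u_{n_4},u_{n_5},u_{n_6}),
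\end{equation}
where $k=n_1+n_2+n_3$, $\psi=\psi(n_1,n_2,n_3)$ and $\psi'=\psi(n_4,n_5,n_6)$. For \eqref{trunc}, the sum is restricted to $|k|\le J$.

Taking $m=1$ and $m=\xi^2$ gives conservation of mass and energy, for smooth solutions and for \eqref{trunc}. If $m$ has compact support, \eqref{dE} holds for every solution: the symbols involved are bounded and $H^\frac13\subset L^6$, so all sums converge absolutely.

\begin{lemma}\label{lm:block}
Let $\frac13<s<\frac12$ and $s'\ge s$. Let $u$ solve \eqref{sys} or \eqref{trunc} on $[0,T]$, with $\|u\|_{L^\infty H^s}\le R$ and $\|u\|_{L^\infty H^{s'}}\le R'$. Then, for $K\ge2$ and $t\in[0,T]$,
\[
\|\PP_Ku(t)\|^2\le\sum_{K/4\le|n|\le2K}|u_n(0)|^2+C(R^2+TR^4)(R')^2K^{-2s'-(4s-1)}.
\]
\end{lemma}

\begin{proof}
Take $m(\xi)=\chi(\xi/K)$, where $0\le\chi\le1$ is supported in $\{\frac14\le|\xi|\le2\}$ and equals $1$ on $\{\frac12\le|\xi|\le1\}$. By \eqref{psi}, $|\psi|\les K^{-2}$ and $|k(\psi-\psi')|\les K^{-1}$. Both symbols vanish unless the largest frequency has size $L\ges K$. Also $\|\PP_{\le L}u\|_{\ell^1}\les RL^{\frac12-s}$. By \eqref{young}, the quartic part of $\E_m$ and the right-hand side of \eqref{dE} are bounded, respectively, by constant multiples of
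\[
K^{-2}(R')^2R^2\sum_{L\ges K}L^{-2s'+1-2s}\qquad\text{and}\qquad K^{-1}(R')^2R^4\sum_{L\ges K}L^{-2s'+2-4s}.
\]
Both sums converge, and the claim follows.
\end{proof}

\begin{lemma}\label{lm:compact}
Let $\frac13<s<\frac12$ and $s'\ge s$.
\begin{enumerate}
\item[(i)] For each $R$ there is $T_1=T_1(R)>0$ such that the solutions of \eqref{trunc} with $\|u(0)\|_{H^s}\le R$ are bounded in $L^\infty([0,T_1];H^s)$, uniformly in $J$.
\item[(ii)] A family of solutions of \eqref{sys} or \eqref{trunc} that is bounded in $L^\infty([0,T];H^s)$, and whose data are precompact in $H^{s'}$, is precompact in $C([0,T];H^{s'})$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) Let $T\le1$ and $X=\sup_{[0,T]}\|u\|_{H^s}$. Using \eqref{lip} for $|n|\le K_0$, and Lemma~\ref{lm:block} for $K>K_0$, we get
\[
X^2\les R^2+(X^4+X^6)(K_0^{1-4s}+T^2K_0^4).
\]
Choose $K_0$ large and then $T$ small, and use a continuity argument.

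(ii) Since $4s-1>\frac13$, Lemma~\ref{lm:block} improves a bound in $L^\infty H^r$, $s\le r\le s'$, to a bound in $L^\infty H^{\min(s',r+1/6)}$. After finitely many steps the family is bounded in $L^\infty H^{s'}$. One more application shows that its high frequency tails are uniformly small in $H^{s'}$. We conclude by \eqref{lip} and the Arzel\`a-Ascoli theorem.
\end{proof}

\begin{proposition}\label{prop:global}
Let $\frac25<s<\frac12$. For every $u_0\in H^s$, equation \eqref{sys} has a global solution with data $u_0$ such that $\sup_{|t|\le T}\|u(t)\|_{H^s}\le C(T,\|u_0\|_{H^s})$ for all $T$. If $u_0$ is smooth, so is this solution.
\end{proposition}

\begin{proof}
Letting $J\to\infty$ in Lemma~\ref{lm:compact}, we see that smooth data have smooth solutions, for a time depending only on their $H^s$-norm. It suffices to prove the stated bound for a smooth solution on $[0,T]$. Indeed, smooth solutions then extend globally, and Lemma~\ref{lm:compact}\,(ii) gives the general case by approximation. Below, constants may depend on $\|u_0\|_{H^s}$.

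Let $N$ be a large dyadic number and $m(\xi)=N^2m_0(\xi/N)$. Here $m_0$ is smooth, even and positive for $\xi\ne0$. It equals $\xi^2$ for $|\xi|\le1$ and $|\xi|^{2s}$ for $|\xi|\ge2$. Since $s<\frac12$,
\[
\|q'''\|_{L^\infty}\les1,\qquad\|q'''\|_{L^1}\les N,\qquad\|q''''\|_{L^1}\les1 .
\]
If all six frequencies in \eqref{dE} are at most $N/3$, then $\psi=\psi'=1$. Let $n^*$ be the third largest of $|n_1|,\dots,|n_6|$. We claim that
\begin{equation}\label{symbol}
|k(\psi-\psi')|\les\min(N,n^*).
\end{equation}
The bound by $N$ follows from \eqref{psi}, and so does the bound by $n^*$ if $|k|\le10n^*$. Otherwise each triple contains exactly one of the two largest frequencies, say $n_3$ and $n_6$. The vectors $p$ of the two triples are then $\pm(k,k,0)+O(n^*)$. As $\psi$ is even, the gradient bound in \eqref{psi} gives $|\psi-\psi'|\les n^*/|k|$, which proves \eqref{symbol}.

Choose $E\sim N^{1-s}$ with $\sum m(n)|u_n(0)|^2\le\frac14E^2$. For large $N$ we have $1\le E\le N$. Suppose that $\sum m(n)|u_n|^2\le E^2$ on $[0,t]$. By conservation of mass,
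\[
\|\PP_Lu\|\les\min(1,E/L)\quad(L\les N),\qquad \|\PP_Lu\|\les EN^{-1}(L/N)^{-s}\quad(L\ges N).
\]
Hence $\|u\|_{H^{1/4}}^2\les E^\frac12$, so the quartic part of $\E_m$ is $O(E)$. Moreover, for $L\ges N$,
\[
\sum_{|n|\les L}|u_n|\les E^\frac12(L/N)^{\frac12-s},\qquad
\sum_{|n|\les L}\min(N,|n|)\,|u_n|\les EN^\frac12(L/N)^{\frac12-s}.
\]
By \eqref{dE}, \eqref{symbol} and \eqref{young},
\[
\Big|\frac d{dt}\E_m(u)\Big|\les E^\frac92N^{-\frac32}\sum_{L\ges N}(L/N)^{2-6s}\les E^2N^{1-\frac52s}.
\]
Since $s>\frac25$, we obtain $\sum m(n)|u_n(t)|^2\le\frac12E^2$ once $N$ is large in terms of $T$. By continuity the bound holds on all of $[0,T]$, and $\|u\|_{H^s}\les E$ there.
\end{proof}

\section{Nonlinear estimate}\label{sec:nonlin}

In this section we fix an envelope $(c_K)$ and $\lambda\in\R$. Constants may depend on $G$ and on upper bounds for $c_1$ and $|\lambda|$. For $0<\delta\le1$ we put
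\[
d_K=\min(\delta K,1)\,c_K,\qquad\text{so that}\qquad\sum_Kc_Kd_K=\delta\,\Gamma(\delta).
\]

We estimate $\N$ by integrating by parts in time, as in \cite{TT,BIT,KO}. Substituting the equation for the time derivative would lose logarithms, which we cannot afford. We use instead a modulus of continuity that combines H\"older regularity of order $\frac12$, as in Bourgain's spaces \cite{BO93}, with the Lipschitz regularity allowed by the resonant terms. Given $\alpha,\Gamma\ge0$ and $\beta\in\{0,\frac15\}$, let
\[
\varpi_L(h)=h^\frac12+h\,\Gamma+h\,\alpha L^{1+\beta}.
\]
We say that $f:I\to\ell^2$ is \emph{controlled by $(b_L)$ with constant $H$} if, for all $L$ and all $t,t'\in I$ with $|t-t'|\le1/L$,
\[
\|\PP_Lf(t)\|\le b_L,\qquad\|\PP_L(f(t)-f(t'))\|\le Hb_L\,\varpi_L(|t-t'|).
\]

\begin{lemma}\label{lm:osc}
Let $(e_L)$ be $(c_L)$ or $(d_L)$, and let $I$ be an interval of length $h$. Suppose that $f^1$ is controlled by $(e_L)$, that $f^2,f^3$ are controlled by $(c_L)$, and that $\phi=\PP_K\phi$ is controlled by $1$, all with constant $H$. Then
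\[
\bigg|\int_I\sum_n\N_n(f^1,f^2,f^3)\cdot\phi_n\,dt\bigg|
\les e_K\Big(h^\frac12+Hh\big(1+\Gamma h^\frac12+\alpha K^\beta(1+\gamma_K)\big)\Big).
\]
\end{lemma}

\begin{proof}
Decompose the three inputs into blocks, and let $L\ge L'\ge L''$ be these blocks in decreasing order. Then $L\ges K$. Since $e_L/c_L$ is nondecreasing, the product of the three bounds is at most $e_Lc_{L'}c_{L''}$. By \eqref{env}, $e_L\les e_K(L/K)^\frac35$.

Split further according to the ordering of the $|p_j|$, say $|p_1|\ge|p_2|\ge|p_3|\ge1$, and according to $W\le|\Phi|<2W$. We have $|p_1|\sim L$. Also
\[
|\Phi|\ge3|p_1|\ge2\max(|n|,|n_1|,|n_2|,|n_3|),
\]
so $W\ge\max(K,L)$. Finally, separate the two cases below.

On each resulting piece, let $e_KS$ be the supremum of $\sum|n||f^1_{n_1}||f^2_{n_2}||f^3_{n_3}||\phi_n|$ over all sequences obeying the given $\ell^2$-bounds. Suppose that $|p_3|\les P$ on the piece. For fixed $p_3$, the sum without the factor $|n|$ is bounded by a product of two bilinear sums. The Cauchy-Schwarz inequality and \eqref{young} therefore give
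\begin{equation}\label{S}
e_KS\les K\,e_Lc_{L'}c_{L''}\min\big(P,(L'L'')^\frac12\big).
\end{equation}
We claim that, summing over all pieces,
\begin{equation}\label{sums}
\sum SW^{-\frac12}\les1,\qquad\sum SL^{1+\beta}W^{-1}\les K^\beta(1+\gamma_K).
\end{equation}

\step{Case 1: $|p_2|\ge\frac14|p_1|$.}
Here we can take $P=W/L^2\ges1$. By \eqref{S} and \eqref{env},
\[
SW^{-\frac12}\les(K/L)^\frac25(L'L'')^{-\frac25}P^{-\frac12}\min\big(P,(L'L'')^\frac12\big).
\]
The sum over $W$ is $O\big((K/L)^\frac25(L'L'')^{-\frac3{20}}\big)$. This is summable in $L,L',L''$, even after multiplication by $(L/K)^\beta$. Since $LW^{-1}\les W^{-\frac12}$, both bounds in \eqref{sums} follow.

\step{Case 2: $|p_2|<\frac14|p_1|$.}
Now all four frequencies are comparable to $|p_1|$, so $L\sim L'\sim L''\sim K$ and $K\le W\les K^3$. We can take $P=(W/K)^\frac12$, which gives $S\les\gamma_K(W/K)^\frac12$. The first sum in \eqref{sums} is $O(\gamma_KK^{-\frac12}\log2K)=O(1)$. The second is $O(K^\beta\gamma_K)$.

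\smallskip
It remains to integrate in time. A piece with $W\le1/h$ contributes $O(e_KSh)$, and $h\le W^{-\frac12}h^\frac12$.

If $W>1/h$, extend the four functions by constants outside $I$, and replace each of them by its average over $[t,t+1/W]$. Relative to its $\ell^2$-bound, each function changes by $O(H\varpi_L(1/W))$, and each average has time derivative $O(WH\varpi_L(1/W))$. We integrate by parts in the term that contains only averages. The piece then contributes
\[
O\Big(e_KS\big(W^{-1}+hH\varpi_L(1/W)\big)\Big).
\]
Here $W^{-1}\le W^{-\frac12}h^\frac12$ and $\varpi_L(1/W)\le W^{-\frac12}(1+\Gamma h^\frac12)+\alpha L^{1+\beta}W^{-1}$. The lemma now follows from \eqref{sums}.
\end{proof}

Let $u,v$ be solutions of \eqref{sys} on an interval $I$, with
\begin{equation}\label{uv}
\|\PP_Ku(t)\|+\|\PP_Kv(t)\|\le c_K\qquad\text{for all $K$ and all $t\in I$.}
\end{equation}
We measure their difference $w=u-v$ by the continuous function
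\[
D(t)=\sup_K\frac{\|\PP_Kw(t)\|}{Kc_K}\le1 .
\]
Let $\delta\in(0,1]$ and $\alpha\les1$ satisfy
\begin{equation}\label{delta}
\sup_ID\le\delta,\qquad\sup_I\big(|A(u)-\lambda|+|A(v)-\lambda|\big)\le\alpha .
\end{equation}
Then
\begin{equation}\label{dA}
\|\PP_Kw\|\le d_K,\qquad|A(u)-A(v)|\les\delta\,\Gamma(\delta).
\end{equation}
Write $\N^u=\N(\wt u,\wt u,\wt u)$ and
\[
\N^w=\N^u-\N^v=\N(\wt w,\wt u,\wt u)+\N(\wt w,\wt u,\wt v)+\N(\wt w,\wt v,\wt v).
\]
By \eqref{inter},
\begin{equation}\label{weq}
\partial_t\wt w_n=in(A(u)-\lambda)\wt w_n+in(A(u)-A(v))\wt v_n+Q_n+\N^w_n,\qquad\|\PP_KQ\|\les\gamma_Kd_K .
\end{equation}
A \emph{diagonal form on the block $K$} is a form $\B(f,f')=\sum f_n\cdot\B_nf'_{-n}$, where $n$ runs over the block $K$ and the $\B_n$ are constant matrices of norm $O(1)$.

\begin{proposition}\label{prop:nonlin}
There is $T_0\in(0,1]$ with the following property. Assume \eqref{uv} and \eqref{delta} on an interval $I$ of length $h\le T_0$, and set
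\[
\eps_K=h^\frac12\big(1+h\Gamma(\delta)\big)+h\alpha\gamma_K .
\]
Then every diagonal form on the block $K$ satisfies
\begin{align}
\Big|\int_I\B(\N^u,\wt u)\,dt\Big|&\les c_K^2\big(h^\frac12+h\alpha\gamma_K\big),\label{uu}\\
\Big|\int_I\B(\N^u,\wt w)\,dt\Big|+\Big|\int_I\B(\N^w,\wt u)\,dt\Big|&\les c_Kd_K\,\eps_K,\label{uw}\\
\Big|\int_I\B(\N^w,\wt w)\,dt\Big|&\les d_K^2\,\eps_K .\label{ww}
\end{align}
\end{proposition}

\begin{proof}
By Lemma~\ref{lm:osc}, it suffices to prove two facts, both with $\beta=0$ and with constant $O(1)$. The first is that $\wt u,\wt v$ are controlled by $(c_K)$, with $\Gamma=0$. The second is that $\wt w$ is controlled by $(d_K)$, with $\Gamma=\Gamma(\delta)$. Let $\tau\le\min(1/K,T_0)$ be the length of a subinterval of $I$. By \eqref{env},
\begin{equation}\label{tau}
\tau(1+\gamma_K)\les\tau^\frac45\le T_0^\frac3{10}\tau^\frac12 .
\end{equation}

\step{Part 1.}
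By \eqref{young} and \eqref{env},
\[
\|\PP_KF(u,u,u)\|\les\sum_{L\ges K}c_LL^\frac15\les K^\frac15c_K .
\]
Hence $\|\partial_t\PP_K\wt u\|\les K^\frac65c_K$. We may therefore apply Lemma~\ref{lm:osc} with $\beta=\frac15$, with $\Gamma=0$, with $1$ in place of $\alpha$, and with $\phi$ independent of time. It shows that the integral of $\PP_K\N^u$ over our subinterval has norm
\[
O\big(c_K(\tau^\frac12+\tau K^\frac25)\big)=O(c_K\tau^\frac12).
\]
The other terms in \eqref{inter} contribute $O(c_K\tau(\alpha K+\gamma_K))$. In view of \eqref{tau}, this proves the first fact for $\wt u$. The same argument applies to $\wt v$.

\step{Part 2.}
If $K\ge1/\delta$, then $d_K=c_K$, and the required bound for $\PP_K\wt w$ follows from Part~1. The finitely many remaining blocks are Lipschitz in time. So $\wt w$ is controlled by $(d_K)$ with some smallest constant $H<\infty$.

Let $K<1/\delta$. By \eqref{dA}, the second term on the right of \eqref{weq} has norm $O(\Gamma(\delta)d_K)$ on the block $K$. Using Lemma~\ref{lm:osc} for $\N^w$, and then \eqref{tau}, we bound the increment of $\PP_K\wt w$ by
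\[
Cd_K\Big(\varpi_K(\tau)+(1+H)\,\tau\big(1+\gamma_K+\Gamma(\delta)\tau^\frac12\big)\Big)
\les d_K\varpi_K(\tau)\big(1+T_0^\frac3{10}(1+H)\big).
\]
Thus $H\les1+T_0^\frac3{10}H$, and $H\les1$ if $T_0$ is small.
\end{proof}

\begin{corollary}\label{cor:nonlin}
In the setting of Proposition~\ref{prop:nonlin}, let $t_0,t\in I$. For every subset $\mathcal S=-\mathcal S$ of the block $K$,
\begin{equation}\label{mass}
\Big|\sum_{n\in\mathcal S}\big(|u_n(t)|^2-|u_n(t_0)|^2\big)\Big|\les c_K^2\big(h^\frac12+h\alpha\gamma_K\big).
\end{equation}
Moreover,
\begin{equation}\label{D}
D(t)^2\le D(t_0)^2+C\delta\int_I|A(u)-A(v)|\,dt'+C\delta^2\Big(h\gamma^*(\delta)+h^\frac12\big(1+h\Gamma(\delta)\big)\Big).
\end{equation}
\end{corollary}

\begin{proof}
The matrix $A(u)-\lambda$ is real symmetric, and $G(u_n,u_n,\overline{u_n},\overline{u_n})$ is real. So the first two terms on the right of \eqref{inter} do not change $|u_n|$, and \eqref{mass} follows from \eqref{uu}. In the same way, \eqref{weq} and \eqref{ww} give
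\[
\|\PP_Kw(t)\|^2-\|\PP_Kw(t_0)\|^2\les Kc_Kd_K\int_I|A(u)-A(v)|\,dt'+d_K^2(h\gamma_K+\eps_K).
\]
Divide by $(Kc_K)^2$, and use $d_K/(Kc_K)=\delta\min(1,\frac1{\delta K})$.
\end{proof}

\section{Global well-posedness and invariance of the Gibbs measure}\label{sec:gwp}

\begin{proof}[Proof of Theorem~\ref{th:gwp}]
A global solution exists by Proposition~\ref{prop:global}. Let $u$ be any solution on $[0,T]$ with data $u_0\in\Y^\Theta$, bounded in $H^s$ for some $\frac13<s<\frac12$. Apply Lemma~\ref{lm:block} with $s'=s$. Since $\sum_KK^{2-6s}<\infty$, we get
\begin{equation}\label{prop}
\sum_{K\le N}K\sup_{[0,T]}\|\PP_Ku\|^2\les1+\|\PP_{\le2N}u_0\|_{H^{1/2}}^2\les\Theta(\log2N),\qquad N\ge1 .
\end{equation}
In particular, $u\in L^\infty([0,T];\Y^\Theta)$.

Let $v$ be another solution on $[0,T]$ with the same data, and suppose that $v\ne u$. Define an envelope by
\[
\gamma_K=\sum_L\nu(K,L)\,L\sup_{[0,T]}\big(\|\PP_Lu\|+\|\PP_Lv\|\big)^2 .
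\]
Then \eqref{uv} holds. By \eqref{nu} and \eqref{prop},
\[
\Gamma(2^{-k})\les\sum_{l\ge0}2^{-\frac l5}\Theta(k+l)\les\Theta(k),\qquad k\ge1 .
\]
The function $D$ is continuous, vanishes at $0$, and is not identically zero. For large $k$, let $t_k$ be the first time at which $D=2^{-k}$. Set $h_k=t_k-t_{k+1}>0$, so that $\sum h_k\le T$. Apply \eqref{D} and \eqref{dA} on $[t_{k+1},t_k]$, with $\delta=2^{-k}$ and $\lambda=0$. For large $k$ this gives
\[
\frac34\les h_k\Theta(k)+h_k^\frac12\big(1+h_k\Theta(k)\big).
\]
Since $h_k\to0$, it follows that $h_k\ges1/\Theta(k)$ for large $k$. By \eqref{osgood}, $\sum h_k=\infty$, a contradiction. This proves (i).

For (ii), take a sequence of data converging in $\Y^\Theta\cap H^s$, for the topology of $H^s$. By (i), the corresponding solutions are those of Proposition~\ref{prop:global}. By Lemma~\ref{lm:compact}\,(ii), they are precompact in $C([-T,T];H^s)$. Every limit point is a solution with the limiting data, so (i) shows that the whole sequence converges.
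\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:gibbs}]
Under $\rho_0$, the coefficients $u_n$, $n\ge0$, are independent Gaussian vectors with variance $\sim\langle n\rangle^{-2}$. So $K\|\PP_Ku\|^2$ has mean $O(1)$ and variance $O(1/K)$. By the Borel-Cantelli lemma, it is almost surely bounded in $K$. Hence $\rho_0(\Y^\Theta)=1$.

Let $\Psi(t)$ be the flow of Theorem~\ref{th:gwp}, and let $\Psi_J(t)$ be that of \eqref{trunc}. Fix $\frac25<s<\frac12$. We claim that
\begin{equation}\label{conv}
\Psi_J(t)\PP_{\le J}u_0\to\Psi(t)u_0\quad\text{in }H^s,\qquad\text{for all }u_0\in\Y^\Theta,\ t\in\R .
\end{equation}
Let $R_1=1+\sup_{|t'|\le|t|}\|\Psi(t')u_0\|_{H^s}$. On an interval of length $T_1(R_1)$, convergence follows from Lemma~\ref{lm:compact} and uniqueness. The limit stays in $\Y^\Theta$, so we can repeat the argument on finitely many such intervals. This proves \eqref{conv}.

Write \eqref{gibbs} as $d\rho=f\,d\rho_0$. The flow $\Psi_J(t)$ is Hamiltonian for a constant Poisson bracket, so it preserves Lebesgue measure. It also preserves mass and energy. Hence, for every bounded continuous $\varphi:H^s\to\R$,
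\[
\int\varphi\big(\Psi_J(t)\PP_{\le J}u\big)f(\PP_{\le J}u)\,d\rho_0=\int\varphi(\PP_{\le J}u)f(\PP_{\le J}u)\,d\rho_0 .
\]
We have $f(\PP_{\le J}u)\to f(u)$ almost surely. These densities are also bounded in $L^2(\rho_0)$. This is clear if $G(a,a,a,a)\ge0$ for all $a$. In general, it follows by applying to each component of $u$ the bound
\[
\sup_J\int\mathbf 1_{\{\|\PP_{\le J}u\|\le R\}}\exp\big(C\|\PP_{\le J}u\|_{L^4}^4\big)\,d\rho_0<\infty\qquad(C,R<\infty)
\]
of Lebowitz-Rose-Speer and Bourgain \cite{LRS,BO94}. By \eqref{conv} we can pass to the limit, and we obtain $\int\varphi\circ\Psi(t)\,d\rho=\int\varphi\,d\rho$.
\end{proof}

\section{Non-uniqueness}\label{sec:nonuniq}

We now prove Theorem~\ref{th:nonuniq}. We may assume that $\frac9{20}\le s<\frac12$. We identify $\R^2$ with $\C$, and write $\ft u(n)=u_n\cdot(1,i)$ for the Fourier coefficients of the complex-valued function $u$.

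There are three parameters, chosen in this order: a large constant $B$, a small $\eta>0$, and a large integer $j_0$. The number $\epsilon:=B\sqrt\eta$ will be small. Implicit constants do not depend on these parameters. We write $o(1)$ for a quantity that tends to $0$ as $j_0\to\infty$, with $B$, $\eta$, $s$ and $\Theta$ fixed, uniformly in everything else.

\subsection{The initial data}
For $j\ge j_0$, let $\ell_j=e^{\eta j}$. Choose integers $n_j\equiv1\pmod4$ of sign $(-1)^j$ such that $N_j:=|n_j|$ lies in $[e^{\ell_j},e^{\ell_j}+4)$. Set
\[
g_j=\Theta(\ell_j),\qquad a_j=(g_j/N_j)^\frac12,\qquad\gs_j=\mu n_ja_j^2=\pm g_j,\qquad u_0=\sum_{j\ge j_0}a_je^{in_jx}.
\]
We have $e^{\eta/2}\le g_{j+1}/g_j\le e^{2\eta}$, and the signs of the $\gs_j$ alternate. Hence
\begin{equation}\label{g}
\sum_{i=j_0}^jg_i\les\frac{g_j}\eta,\qquad\Big|\sum_{i=j_0}^j\gs_i\Big|\le g_j,\qquad\sum_{i\ge j_0}g_{i+1}\Big(\frac{N_i}{N_{i+1}}\Big)^\frac15=o(1).
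\end{equation}
In particular $u_0\in\Y^\Theta$. Also $\|u_0\|_{\FL^{s,1}}=o(1)$.

The growth rate produced by the waves $j_0,\dots,j$ will be
\[
\omega_j=\Big(2\sum_{i=j_0}^jg_i^2\Big)^\frac12 .
\]
For $j\ge j_1:=j_0+\lceil1/\eta\rceil$, at least $1/\eta$ terms of this sum are comparable to $g_j^2$. Therefore
\begin{equation}\label{omega}
g_j\les\sqrt\eta\,\omega_j,\qquad\omega_{j-1}=(1+O(\eta))\,\omega_j .
\end{equation}
So the collective rate $\omega_j$ is much larger than the rate $g_j$ of a single wave. This is why we will not need to follow a wave after it saturates.

For $J>j_1$ and $0\le\kappa\le1$, let $\delta_J=1/N_{J+1}$, and let $u=u_{J,\kappa}$ be the smooth global solution of \eqref{mkdv} with data
\begin{equation}\label{data}
u_{J,\kappa}(0)=\sum_{j=j_0}^Ja_j\big(e^{in_jx}+\kappa\,\delta_Jn_je^{-in_jx}\big).
\end{equation}
As $J\to\infty$, these data converge to $u_0$ in $\FL^{s,1}$, uniformly in $\kappa$. They are bounded in $\Y^\Theta$, and have norm at most $1$ in $H^{9/20}$.

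By uniqueness, $u(t,x+\pi)=-u(t,x)$, so $u$ has only odd frequencies. The function
\[
v(t,x)=-iu\big(t,x+\tfrac\pi2\big)
\]
is also a solution, and $w=u-v=2\Pi u$. If $\kappa=0$, then $u=v$ by uniqueness.

We apply Section~\ref{sec:nonlin} to $u$ and $v$, with $\lambda=2\mu\|u(0)\|^2$. The matrix $A(u)-\lambda$ is the map $z\mapsto\mu\Sigma\overline z$ on $\C$, where $\Sigma=\Sigma(u)=-\Sigma(v)$. Hence
\begin{equation}\label{AS}
|A(u)-\lambda|+|A(v)-\lambda|=|A(u)-A(v)|=2|\Sigma| .
\end{equation}
By Proposition~\ref{prop:global} and Lemma~\ref{lm:block}, with $s=s'=\frac9{20}$, condition \eqref{uv} holds on $[0,1]$ for the envelope
\[
\gamma_K=C_*\Big(K^{-\frac15}+\sum_{i\ge j_0}g_i\,\nu(K,N_i)\Big),
\]
where $C_*$ is an absolute constant. We have $\gamma_1\sim1$. If the block $K$ contains $N_i$, then $\gamma_K\sim g_i$ and $c_K\sim a_i$. No block contains two of the $N_i$.

For small $\delta$, define $j(\delta)$ by $N_{j(\delta)+1}\le1/\delta<N_{j(\delta)+2}$. By \eqref{nu} and \eqref{g},
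\begin{equation}\label{Gam}
\Gamma(\delta)\les g_{j(\delta)}/\eta,\qquad\gamma^*(\delta)\les g_{j(\delta)} .
\end{equation}

\subsection{The amplification step}
The quantities that we follow are
\[
\sigma_i=2\ft u(n_i)\ft u(-n_i),\qquad X_j=\sum_{i=j_0}^j\sigma_i,\qquad Y_j=\frac{\sqrt{-1}}{\omega_j}\sum_{i=j_0}^j\gs_i\sigma_i,\qquad Z_j^\pm=X_j\pm Y_j .
\]
Let
\[
\mathcal T(\delta)=6\int_{\log(1/\delta)}^\infty\frac{dr}{\Theta(r)} .
\]
This is finite, and tends to $0$ with $\delta$, because \eqref{osgood} fails.

\begin{definition}
A pair $(t,\delta)$ is \emph{admissible} for $u_{J,\kappa}$ if $j=j(\delta)$ satisfies $j_1\le j\le J$, if $0\le t\le\mathcal T(\delta)$, and if
\[
\sup_{[0,t]}D\le B\delta,\qquad|Z_j^+(t)|=\omega_j\delta,\qquad|Z_j^-(t)|\le2\omega_j\delta .
\]
\end{definition}

\begin{proposition}\label{prop:step}
The parameters $B,\eta,j_0$ can be chosen so that the following holds for all $J$ and $\kappa$. If $(t_*,\delta)$ is admissible and $j(2\delta)\ge j_1$, then $(t',2\delta)$ is admissible for some $t'>t_*$.
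\end{proposition}

\begin{proof}
Write $j=j(\delta)$, $g=g_j$, $\omega=\omega_j$, and drop the index $j$ from $X,Y,Z^\pm$. Since $\log(1/\delta)\le2\ell_j$, we have $1/\omega\le1/g\le4/\Theta(\log\frac1\delta)$. Hence
\begin{equation}\label{time}
t_*+1/\omega\le\mathcal T(2\delta)=o(1).
\end{equation}
Let $I=[t_*,t^*]$ be the largest interval of length at most $1/\omega$ on which $D\le3B\delta$. We use Section~\ref{sec:nonlin} on subintervals of $[0,t^*]$, with $3B\delta$ in place of $\delta$. By \eqref{dA}, \eqref{AS} and \eqref{Gam},
\begin{equation}\label{crude}
\alpha:=2\sup_{[0,t^*]}|\Sigma|\les B\delta g/\eta .
\end{equation}
Since $g\les\Theta(1)\log^2(1/\delta)$, we get $\alpha\le\delta^\frac12$. Thus $\alpha\gamma_K=o(1)$ for $K\le\delta^{-2}$. For these $K$, the right-hand side of \eqref{mass} on $[0,t^*]$ is $o(1)c_K^2$. Also $\eps_K=o(1)$ on subintervals of $I$, because $\Gamma(\delta)/\omega\les\eta^{-\frac12}$ and $1/\omega=o(1)$.

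\step{Part 1: the unsaturated waves.}
Let $k\le j$. Then $\delta N_k\le N_j/N_{j+1}=o(1)$. On $I$, the bound on $D$ gives $|\ft u(-n_k)|\les B\delta N_ka_k=o(a_k)$. Combining this with \eqref{mass} for $\mathcal S=\{\pm n_k\}$, we find
\begin{equation}\label{pump}
z_k:=|\ft u(n_k)|^2-|\ft u(-n_k)|^2=(1+o(1))a_k^2,\qquad|\sigma_k|\les B\delta g_k .
\end{equation}

\step{Part 2: the mean field.}
We claim that, on $I$,
\begin{equation}\label{SigX}
\Sigma=X+O(\epsilon\omega\delta).
\end{equation}
Indeed, $\Sigma-X$ is the sum of $\ft u(n)\ft w(-n)$ over those $n\equiv1\pmod4$ that differ from $n_{j_0},\dots,n_j$. We divide the blocks into three groups.

The blocks $K>\delta^{-2}$ contribute at most $\sum_{K>\delta^{-2}}c_K^2\les\delta^\frac85$.

The blocks containing some $N_k$ with $k>j$ contribute at most a constant times
\[
\sum_{k>j}g_k\min(B\delta,1/N_k)\les B\delta g,
\]
by \eqref{g} and $\delta N_{j+2}>1$.

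In every other block, the modes with $|n|\notin\{N_{j_0},\dots,N_j\}$ vanish at time $0$. By \eqref{mass}, they have norm $o(1)c_K$ on $I$. These blocks therefore contribute $o(1)\sum c_Kd_K=o(\delta g)$.

Now \eqref{SigX} follows from \eqref{omega}.

\step{Part 3: the instability.}
Let $k\le j$, and note that $\sigma_k=\ft u(n_k)\ft w(-n_k)$. Applying \eqref{split} at $n_k$ and at $-n_k$, we see that the linear terms and the mass terms cancel in $\partial_t\sigma_k$. What remains is
\[
\partial_t\sigma_k=-i\mu n_kz_k(2\Sigma-\sigma_k)+\B(\N^u,\wt w)+\B'(\N^w,\wt u),
\]
where $\B,\B'$ are diagonal forms supported at the frequencies $\pm n_k$. By \eqref{uw}, the integral of the last two terms over any subinterval of $I$ is $o(1)c_Kd_K=o(\delta g_k)$. Using \eqref{pump}, \eqref{crude} and $|I|\le1/\omega$, we obtain
\[
\sigma_k(t)=\sigma_k(t_*)-i\gs_k\int_{t_*}^t(2\Sigma-\sigma_k)\,dt'+o(\delta g_k),\qquad t\in I .
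\]
Summing over $k$, with the weights $1$ and $i\gs_k/\omega$, gives
\begin{align*}
X(t)&=X(t_*)+\omega\int_{t_*}^tY\,dt'-2i\Big(\sum_{k\le j}\gs_k\Big)\int_{t_*}^t\Sigma\,dt'+o(\omega\delta),\\
Y(t)&=Y(t_*)+\omega\int_{t_*}^t\Sigma\,dt'-\frac1\omega\int_{t_*}^t\sum_{k\le j}g_k^2\sigma_k\,dt'+o(\omega\delta).
\end{align*}
By \eqref{pump}, the last integral term in the second line is $O(B\delta g)=O(\epsilon\omega\delta)$. By \eqref{g} and \eqref{omega}, $|\sum_{k\le j}\gs_k|\les\sqrt\eta\,\omega$. Hence \eqref{SigX} and Gronwall's inequality give
\begin{equation}\label{XY}
|X|+|Y|+|\Sigma|\les\omega\delta\quad\text{on }I .
\end{equation}
The constant here does not depend on $B$, provided that $\epsilon\le1$. Inserting \eqref{XY} and \eqref{SigX} in the two equations, we find
\[
Z^\pm(t)=Z^\pm(t_*)\pm\omega\int_{t_*}^tZ^\pm\,dt'+O(\epsilon\omega\delta).
\]
A second application of Gronwall's inequality yields
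\begin{equation}\label{Z}
Z^\pm(t)=e^{\pm\omega(t-t_*)}Z^\pm(t_*)+O(\epsilon\omega\delta),\qquad t\in I .
\end{equation}

\step{Part 4: conclusion.}
By \eqref{D}, \eqref{AS}, \eqref{XY}, \eqref{Gam} and \eqref{omega}, on $I$ we have
\[
D^2\le B^2\delta^2+CB\delta^2+CB^2\delta^2\big(\sqrt\eta+o(1)\big).
\]
Choose $B$ large, then $\eta$ small, then $j_0$ large. Then $D\le2B\delta$ on $I$. By continuity and maximality, $t^*=t_*+1/\omega$.

Let $j'=j(2\delta)$, which is $j$ or $j-1$. By \eqref{pump}, \eqref{XY} and \eqref{omega},
\[
Z_{j'}^\pm=Z^\pm+O(\epsilon\omega\delta),\qquad\omega_{j'}=(1+O(\eta))\,\omega .
\]
By \eqref{Z}, the ratio $|Z_{j'}^+|/(\omega_{j'}\delta)$ equals $1+O(\epsilon)$ at $t_*$ and $e+O(\epsilon)$ at $t^*$. So it equals $2$ at some $t'\in(t_*,t^*)$. At that time,
\[
|Z_{j'}^-|\le(2+O(\epsilon))\,\omega\delta\le4\omega_{j'}\delta .
\]
Together with \eqref{time}, this shows that $(t',2\delta)$ is admissible.
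\end{proof}

\subsection{Passage to the limit}

\begin{proof}[Proof of Theorem~\ref{th:nonuniq}]
Fix the parameters as in Proposition~\ref{prop:step}, with $j_0$ so large that $\|u_0\|_{\FL^{s,1}}<\eps$. We have $j(\delta_J)=J$. For the data \eqref{data},
\[
\sigma_k(0)=2\kappa\mu\delta_J\gs_k,\qquad X_J(0)\in\R,\qquad Y_J(0)=i\kappa\mu\delta_J\omega_J,\qquad D(0)\le2\delta_J .
\]
So $|Z_J^+(0)|=|Z_J^-(0)|\ge\kappa\,\omega_J\delta_J$, and these quantities are proportional to $\kappa$. Hence there is $\kappa_J\in(0,1]$ such that $(0,\delta_J)$ is admissible for $u_{J,\kappa_J}$.

We now apply Proposition~\ref{prop:step} repeatedly. For each $j$ with $j_1\le j\le J$, we reach an admissible pair $(t,\delta)$ with $j(\delta)=j$. Therefore the solution $u_{J,\kappa_J}$ satisfies
\begin{equation}\label{lower}
\max_{0\le t\le\mathcal T(1/N_{j+1})}|Z_j^+(t)|\ge\frac{\omega_j}{N_{j+2}} .
\end{equation}
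Neither the time interval nor the lower bound depends on $J$.

By Proposition~\ref{prop:global} and Lemma~\ref{lm:compact}\,(ii), any sequence $u_{J,\kappa}$ with $J\to\infty$ has a subsequence that converges in $C([-T,T];H^s)$ for every $T$. The limit solves \eqref{mkdv} with data $u_0$. By Lemma~\ref{lm:block}, it belongs to $L^\infty_{\rm loc}(\R;\Y^\Theta)$.

Let $u^*$ be such a limit of the $u_{J,\kappa_J}$. Since $Z_j^+$ is a polynomial in finitely many Fourier coefficients, $u^*$ satisfies \eqref{lower} for every $j\ge j_1$. Now $Z_j^+$ vanishes whenever $\Pi u=0$, and $\mathcal T(1/N_{j+1})\to0$ as $j\to\infty$. Thus $\Pi u^*(t)\ne0$ for arbitrarily small $t>0$. Set
\[
b_*=\max_{0\le t\le1}\|\Pi u^*(t)\|>0,\qquad u^{b_*}=u^* .
\]
Let $u^0$ be a limit of the $u_{J,0}$, so that $\Pi u^0\equiv0$.

Finally, let $0<b<b_*$. By Theorem~\ref{th:gwp}, the function $\kappa\mapsto\max_{[0,1]}\|\Pi u_{J,\kappa}\|$ is continuous. It vanishes at $\kappa=0$. It exceeds $b$ at $\kappa=\kappa_J$, for large $J$ in the subsequence that defines $u^*$. For each such $J$, choose $\kappa$ at which it equals $b$, and let $u^b$ be a limit of the corresponding solutions. The family $(u^b)$ has all the stated properties.
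\end{proof}

\begin{thebibliography}{99}

\bibitem{BIT} A.~Babin, A.~Ilyin, E.~Titi, \emph{On the regularization mechanism for the periodic Korteweg-de Vries equation}, Comm. Pure Appl. Math. 64 (2011), 591--648.

\bibitem{BO93} J.~Bourgain, \emph{Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations. II. The KdV-equation}, Geom. Funct. Anal. 3 (1993), 209--262.

\bibitem{BO94} J.~Bourgain, \emph{Periodic nonlinear Schr\"odinger equation and invariant measures}, Comm. Math. Phys. 166 (1994), 1--26.

\bibitem{Ch1} A.~Chapouto, \emph{A remark on the well-posedness of the modified KdV equation in the Fourier-Lebesgue spaces}, Discrete Contin. Dyn. Syst. 41 (2021).

\bibitem{Ch2} A.~Chapouto, \emph{A refined well-posedness result for the modified KdV equation in the Fourier-Lebesgue spaces}, J. Dynam. Differential Equations 35 (2023).

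\bibitem{CK} A.~Chapouto, N.~Kishimoto, \emph{Invariance of the Gibbs measures for periodic generalized Korteweg-de Vries equations}, arXiv:2104.07382.

\bibitem{CDP} A.~Cheskidov, M.~Dai, S.~Palasek, \emph{Instantaneous Type I blow-up and non-uniqueness of smooth solutions of the Navier-Stokes equations}, arXiv:2511.09556.

\bibitem{Chr} M.~Christ, \emph{Nonuniqueness of weak solutions of the nonlinear Schr\"odinger equation}, arXiv:math/0503366.

\bibitem{CCT} M.~Christ, J.~Colliander, T.~Tao, \emph{Asymptotics, frequency modulation, and low regularity ill-posedness for canonical defocusing equations}, Amer. J. Math. 125 (2003), 1235--1293.

\bibitem{CKSTT03} J.~Colliander, M.~Keel, G.~Staffilani, H.~Takaoka, T.~Tao, \emph{Sharp global well-posedness for KdV and modified KdV on $\R$ and $\T$}, J. Amer. Math. Soc. 16 (2003), 705--749.

\bibitem{ES} S.~Erbay, E.~\c{S}uhubi, \emph{Nonlinear wave propagation in micropolar media. I, II}, Internat. J. Engrg. Sci. 27 (1989).

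\bibitem{Fo} J.~Forlano, \emph{A remark on the well-posedness of the modified KdV equation in $L^2$}, arXiv:2205.13110.

\bibitem{GMPR} N.~Gismondi, K.~Ma, M.~Pathak, A.~Radu, \emph{Non-unique solutions to the periodic gKdV equation}, arXiv:2606.06916.

\bibitem{KT} T.~Kappeler, P.~Topalov, \emph{Global well-posedness of mKdV in $L^2(\T,\R)$}, Comm. Partial Differential Equations 30 (2005), 435--449.

\bibitem{KSC} C.~Karney, A.~Sen, F.~Chu, \emph{Nonlinear evolution of lower hybrid waves}, Phys. Fluids 22 (1979), 940--952.

\bibitem{KNPSV} C.~Kenig, A.~Nahmod, N.~Pavlovi\'c, G.~Staffilani, N.~Visciglia, \emph{Well-posedness and invariant measures for complex valued modified KdV equation}, arXiv:2501.14920.

\bibitem{KiTs} N.~Kishimoto, Y.~Tsutsumi, \emph{Ill-posedness of the third order NLS equation with Raman scattering term}, Math. Res. Lett. 25 (2018).

\bibitem{KO} S.~Kwon, T.~Oh, \emph{On unconditional well-posedness of modified KdV}, Int. Math. Res. Not. (2012), 3509--3534.

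\bibitem{LRS} J.~Lebowitz, H.~Rose, E.~Speer, \emph{Statistical mechanics of the nonlinear Schr\"odinger equation}, J. Statist. Phys. 50 (1988), 657--687.

\bibitem{LPSV} Z.~Lee, N.~Pavlovi\'c, G.~Staffilani, N.~Visciglia, \emph{Low-regularity invariant measure for the complex-valued mKdV}, arXiv:2603.18310.

\bibitem{Lo} E.~Lorenz, \emph{The predictability of a flow which possesses many scales of motion}, Tellus 21 (1969), 289--307.

\bibitem{MPV} L.~Molinet, D.~Pilod, S.~Vento, \emph{On unconditional well-posedness for the periodic modified Korteweg-de Vries equation}, J. Math. Soc. Japan 71 (2019), 147--201.

\bibitem{NTT} K.~Nakanishi, H.~Takaoka, Y.~Tsutsumi, \emph{Local well-posedness in low regularity of the mKdV equation with periodic boundary condition}, Discrete Contin. Dyn. Syst. 28 (2010), 1635--1654.

\bibitem{Ta} H.~Takaoka, \emph{Well-posedness for the higher order nonlinear Schr\"odinger equation}, Adv. Math. Sci. Appl. 10 (2000), 149--171.

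\bibitem{TT} H.~Takaoka, Y.~Tsutsumi, \emph{Well-posedness of the Cauchy problem for the modified KdV equation with periodic boundary condition}, Int. Math. Res. Not. (2004), 3009--3040.

\bibitem{Tao} T.~Tao, \emph{Global regularity of wave maps. I. Small critical Sobolev norm in high dimension}, Int. Math. Res. Not. (2001), 299--328.

\bibitem{Vi} M.~Vishik, \emph{Instability and non-uniqueness in the Cauchy problem for the Euler equations of an ideal incompressible fluid. Part I}, arXiv:1805.09426.

\bibitem{Yu} V.~Yudovich, \emph{Non-stationary flows of an ideal incompressible fluid}, Zh. Vychisl. Mat. i Mat. Fiz. 3 (1963), 1032--1066.

\end{thebibliography}

\end{document}
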